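\documentclass[a4paper, 10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{titlesec}
\usepackage{hyperref}
\hypersetup{colorlinks = true}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\coul}{|\cdot|^{-1}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
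\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}[.]

\title{The Hartree--Fock model at dissociation:\\ every homonuclear diatomic molecule binds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that two identical neutral atoms always bind in Hartree--Fock theory, whatever their nuclear charge. This includes the noble gases, whose Hartree--Fock interaction is usually described as purely repulsive. The attraction comes from tunneling: at a large distance $L$, the exchange term exceeds the Pauli repulsion by a factor of order $\ln L$. For the hydrogen molecule we show that the resulting energy bound is sharp. More generally, a neutral molecule has an optimal geometry unless it splits into neutral fragments which have no multipole moment and whose densities decay at pairwise different rates. No uniqueness, symmetry or non-degeneracy of the minimizers is assumed. The main tool is the exact asymptotic behavior at infinity of solutions to the Hartree--Fock equations.
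\end{abstract}

\tableofcontents

\section{Introduction and statement of the main theorems}

\subsection{Hartree--Fock model for molecules}
Take $M$ point nuclei with positive integer charges $\bz=(z_1,\dots,z_M)$ at distinct positions $\by=(y_1,\dots,y_M)$ in $\R^3$, and set
\[
Z\coloneqq\sum_m z_m\,,\qquad V(x)\coloneqq\sum_m\frac{z_m}{|x-y_m|}\,,\qquad U\coloneqq\sum_{m<m'}\frac{z_mz_{m'}}{|y_m-y_{m'}|}\,.
\]
The electrons have $q\geq1$ spin states, the physical value being $q=2$. An $N$-electron Hartree--Fock state is an orthogonal projection $\gamma=\sum_{i=1}^N|u_i\rangle\langle u_i|$ on $L^2(\R^3,\C^q)$, with orthonormal orbitals $u_i\in H^1$. Its kernel is the $q\times q$ matrix $\gamma(x,y)=\sum_iu_i(x)u_i(y)^*$ and its density is $\rho_\gamma=\sum_i|u_i|^2$. In the units of \cite{Caz}, its energy is
\begin{equation}\label{eq:HF}
\cE(\gamma)\coloneqq\Tr(-\Delta\gamma)-\int_{\R^3}V\rho_\gamma+D(\rho_\gamma,\rho_\gamma)-X(\gamma,\gamma)+U\,,
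\end{equation}
where the direct and exchange terms are
\[
D(\rho,\rho')\coloneqq\frac12\iint\frac{\rho(x)\rho'(y)}{|x-y|}\diff x\diff y\,,\qquad
X(\gamma,\gamma')\coloneqq\frac12\iint\frac{\tr\big(\gamma(x,y)\gamma'(y,x)\big)}{|x-y|}\diff x\diff y\,.
\]
Let $E(\bz,\by,N)$ be the infimum of \eqref{eq:HF} over $N$-electron states. The geometry optimization problem for the neutral molecule is
\begin{equation}\label{eq:I}
\boxed{I(\bz)\coloneqq\inf_{\by}E(\bz,\by,Z)\,.}
\end{equation}
We say that $\bz$ is \emph{stable} if every minimizing sequence of positions for \eqref{eq:I} is precompact up to translations. In that case an optimal geometry exists and the nuclei are bound together. A single atom is stable by definition. Our aim is to find out which molecules are stable.

\subsection{Bound states}
The Fock operator of $\gamma$ is $F_\gamma\coloneqq-\Delta-V+\rho_\gamma\ast\coul-K_\gamma$, where $K_\gamma$ has kernel $\gamma(x,y)/|x-y|$. We call \emph{bound state} a set of nuclei together with orthonormal orbitals which solve the Hartree--Fock equations with negative orbital energies,
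\begin{equation}\label{eq:EL}
F_\gamma u_i=-\kappa_i^2u_i\,,\qquad\kappa_i>0\,,\qquad1\leq i\leq N\,.
\end{equation}
A bound state is \emph{neutral} if $N=Z$. We use the following known facts, where $E(N)=E(\bz,\by,N)$.
\begin{enumerate}[noitemsep,label=(H\arabic*)]
\item\label{H1} $E(N)\leq E(N-1)$ for all $N\geq1$, with strict inequality if $N\leq Z$ \cite{LS,Lions}.
\item\label{H2} If $E(N)<E(N-1)$, then $E(N)$ has a minimizer \cite{Fri,Lew}. Every minimizer is then a bound state for a suitable choice of orbitals, since removing $u_i$ gives $\kappa_i^2\geq E(N-1)-E(N)$.
\item\label{H3} The orbitals of a bound state are Lipschitz, smooth away from the nuclei, and exponentially decaying \cite{LS}. With interior elliptic estimates, this gives $|u_i(x)|+|\nabla u_i(x)|\leq Ce^{-c|x|}$.
\end{enumerate}
The total charge of a state is the measure $Q\coloneqq\sum_mz_m\delta_{y_m}-\rho_\gamma$. A neutral bound state is \emph{fully screened} if all its multipole moments vanish, that is, if $\int P\diff Q=0$ for every harmonic polynomial $P$. An atom with a radial density is an example.

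Our first theorem gives the exact tail of the orbitals. The sphere $\Sp$ carries the uniform probability measure.

\begin{theo}[Orbitals at infinity]\label{th:orb}
For every neutral bound state there exist $\kappa\in\{\kappa_1,\dots,\kappa_N\}$ and functions $f_1,\dots,f_N\in L^2(\Sp,\C^q)$, not all zero, such that
\begin{equation}\label{eq:orb}
\lim_{r\to\infty}r^{1-\beta}e^{\kappa r}u_i(r\,\cdot)=f_i\quad\text{in }L^2(\Sp,\C^q)\,,\qquad\text{where }\beta\coloneqq\frac1{2\kappa}\,.
\end{equation}
Moreover, $f_i=0$ whenever $\kappa_i\neq\kappa$.
\end{theo}

We call $\kappa$ the \emph{decay rate} of the bound state. It is unchanged by rigid motions, because $2\kappa=-\lim r^{-1}\ln\int_{|x|>r}\rho_\gamma$. We also introduce the non-zero, non-negative $q\times q$ matrix
\begin{equation}\label{eq:G}
G\coloneqq\sum_i\int_{\Sp}f_i(\omega)f_i(\omega)^*\diff\omega\,.
\end{equation}

\subsection{Main results}
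Let $E_L$ be the lowest Hartree--Fock energy of $2Z$ electrons and two nuclei of charge $Z$ at distance $L$. Let $I(Z)$ be the energy of the neutral atom.

\begin{theo}[Homonuclear diatomic molecules]\label{th:main}
For every integer $Z\geq1$, the molecule $(Z,Z)$ is stable: $L\mapsto E_L$ attains its minimum, and
\[
\min_{L>0}E_L<\liminf_{L\to\infty}E_L\,.
\]
Let $\kappa$, $\beta$ and $G$ be associated with any minimizer of the neutral atom. Then, as $L\to\infty$,
\begin{equation}\label{eq:main}
\boxed{E_L\leq2I(Z)-\big(C_*+o(1)\big)L^{4\beta-1}e^{-2\kappa L}\ln L\,,}
\qquad C_*\coloneqq\frac{4\pi^2}{\kappa^2}\frac{\Gamma(2\beta+1)^2}{\Gamma(4\beta+2)}\tr(G^2)>0\,.
\end{equation}
\end{theo}

For hydrogen we have $I(1)=-1/4$, $\kappa=1/2$, $\beta=1$ and $C_*=1/120$. In this case the bound is sharp, including its constant.

\begin{theo}[Hydrogen molecule]\label{th:H2}
If $Z=1$, then
\[
E_L=-\frac12-\frac1{120}L^3e^{-L}\big(\ln L+O(1)\big)\qquad\text{as }L\to\infty\,.
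\]
The two spins of any minimizer become parallel in this limit: up to a phase, its Slater determinant is within $o(1)$ in $L^2$ of $a\sigma\wedge b\sigma$. Here $a$ and $b$ are the hydrogen ground states at the two nuclei, and $\sigma\in\C^q$ is a unit vector.
\end{theo}

For an arbitrary neutral molecule, we show that only one obstruction to stability is possible. By a \emph{ground state} of a stable molecule we mean an optimal geometry together with a minimizer for that geometry.

\begin{theo}[General neutral molecules]\label{th:gen}
If $\bz$ is not stable, then it can be partitioned into $k\geq2$ stable molecules $\bz_1,\dots,\bz_k$ with
\begin{equation}\label{eq:split}
I(\bz)=I(\bz_1)+\dots+I(\bz_k)\,.
\end{equation}
For every such partition, all the ground states of all the $\bz_j$ are fully screened, and ground states of two different parts have different decay rates. In particular, no two parts consist of the same charges.
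\end{theo}

\begin{cor}\label{cor}
We have $I(\bz\cup\bz)<2I(\bz)$ for every $\bz$. For every $Z\geq1$, the molecule made of $M$ nuclei of charge $Z$ is stable for infinitely many values of $M$.
\end{cor}

Whether neutral atoms bind depends on the model. They never do in Thomas--Fermi theory \cite{Tel}. They always do in the Schr\"odinger theory, where Lieb and Thirring \cite{LT} produced a van der Waals attraction from a correlated trial state. Catto and Lions \cite{CL} proved stability of neutral molecules in Thomas--Fermi--von Weizs\"acker and Hartree theories. Goto \cite{Goto} gave a stability criterion in M\"uller theory. We refer to \cite{LBL} for a survey of geometry optimization.

Neither known mechanism is available in Hartree--Fock theory. A Slater determinant carries no van der Waals correlation. The Hartree model gains energy by adding two overlapping positive functions, and the exclusion principle forbids this for filled shells. For particular molecules such as H$_2$, binding can be checked with explicit trial functions. To our knowledge, no binding theorem valid for all nuclear charges was known.

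Between two fully screened neutral atoms, only tunneling terms remain. Tunneling in nonlinear multiple wells was studied by Daumer \cite{Dau} for Hartree--Fock equations with non-Coulomb potentials. Our starting point is the work of Cazalis \cite{Caz} on the diatomic Hartree model with Coulomb forces. It shows that the interaction energy is $O(L^{-\infty})$ in three dimensions, and it bounds the tunneling gap by means of precise decay estimates for the orbital. Here we need the sign of the exponentially small interaction, for an arbitrary number of orbitals whose structure is unknown.

The logarithm in \eqref{eq:main} has a long history. It appears in Sugiura's evaluation \cite{Sug} of the exchange integral of Heitler and London \cite{HL} for H$_2$. Herring \cite{Her} pointed out that it gives the wrong sign to the singlet--triplet splitting at large distance, and that it is an artifact of neglecting correlations; see also \cite{HF}. Our observation is that Hartree--Fock theory really does contain this term, for every atom, and that it forces binding. There is no conflict with the repulsive curves computed for the noble gases. Already for hydrogen the logarithm takes over only at some fifty Bohr radii, where the energy is far below numerical precision.

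Concerning Theorem~\ref{th:orb}, exponential upper bounds are due to Lieb and Simon \cite{LS}, and the tails of atomic orbitals were derived formally in \cite{HMS}. The point of \eqref{eq:orb} is the exact power of $r$ together with $f\neq0$. Both are needed, since we gain only a logarithm.

\begin{rem}[Closed shells]
The trial state behind \eqref{eq:main} has closed shells if the atom does, and the proof applies to any neutral bound state. The closed-shell minimizer of helium is one. Hence the \emph{restricted} Hartree--Fock energy of He$_2$ also lies strictly below twice that of He for all large $L$.
\end{rem}

\begin{rem}[What is not proved]
We do not decide the case left in Theorem~\ref{th:gen}. For two fully screened atoms with different decay rates, the overlap concentrates near one nucleus and no logarithm appears. We expect that binding can then fail, for instance for HeH, but we have no proof. We also do not show that $\kappa=\min_i\kappa_i$, which is expected but is not needed here.
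\end{rem}

\subsection{Strategy of proof}
We place two neutral bound states at distance $L$ and use the Slater determinant of all their orbitals as a trial state. Following an idea of \cite{LT}, we average its energy over the orientations of the two systems. This removes all the multipolar terms.

Let $S$ denote the size of the overlap between the two sets of orbitals. The cost of making them orthogonal is $O(S^2/L)$ (Lemmas~\ref{lem:HL} and~\ref{lem:av}). If the decay rates agree, the overlap density is spread along a tube of length $L$ and width $\sqrt L$ joining the two systems. The exchange term is minus the Coulomb self-energy of this density. A thin tube has capacity of order $L/\ln L$, so the gain is of order $S^2\ln L/L$ (Lemma~\ref{lem:X}), which is larger than the cost.

To prove Theorem~\ref{th:orb}, we view \eqref{eq:EL} as an ordinary differential equation in $r$ with values in $L^2(\Sp)$, and we study the logarithmic derivative of the norm of its solution. This is in the tradition of Kato \cite{Kato} and Agmon and Nirenberg \cite{AN}; see \cite{FH} for decay rates of linear $N$-body eigenfunctions. The difficulty is that the $\kappa_i$ differ and the orbitals are coupled at long range. We find an almost monotone quantity (Lemma~\ref{lem:mono}), and we show that it converges at an integrable rate (Lemma~\ref{lem:rate}).

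\subsection{Notations and conventions}
The letters $C,c$ denote positive constants which may depend on the bound states under consideration, but not on $r$, $L$ or the orientations. We write $a\lesssim b$ for $a\leq Cb$. Scalar products are antilinear in the first variable, and $\tr$ is the trace of matrices. We let $e_1=(1,0,0)$, write $x=(x_1,x_\perp)$, and set
\[
r_A(x)\coloneqq|x|\,,\qquad r_B(x)\coloneqq|x-Le_1|\,.
\]

\subsection{Organization of the paper}
Theorem~\ref{th:orb} is proved in Section~\ref{sec:orb}. The energy of the trial states is computed in Section~\ref{sec:trial}. Section~\ref{sec:geom} contains the proofs of Theorems~\ref{th:main} and~\ref{th:gen} and of Corollary~\ref{cor}. Theorem~\ref{th:H2} is proved in Section~\ref{sec:H2}.

\section{Properties of the orbitals}\label{sec:orb}

\subsection{A radial equation}
Fix a neutral bound state. Since $K_\gamma u_i=\sum_j\big((u_j^*u_i)\ast\coul\big)u_j$, the equations \eqref{eq:EL} read
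\[
\Big(-\Delta+\kappa_i^2-\frac1{|x|}\Big)u_i+\sum_j\cW_{ij}u_j=0\,,\qquad
\cW_{ij}\coloneqq\big(\delta_{ij}(\delta_0-Q)-u_j^*u_i\big)\ast\coul\,.
\]
The matrix $\cW(x)$ is Hermitian. By neutrality and orthonormality, each entry is the potential of an exponentially decaying charge of total mass zero. Therefore $|\cW(x)|\lesssim|x|^{-2}$ and $|\nabla\cW(x)|\lesssim|x|^{-3}$ for large $|x|$.

Define $w(r)\coloneqq\big(r\,u_i(r\,\cdot)\big)_{i\leq N}$, with values in $L^2(\Sp,\C^q)^N$. For large $r$ it solves
\begin{equation}\label{eq:ode}
w''=\cA(r)w\,,\qquad\cA(r)\coloneqq\cK^2+\frac{\Lambda}{r^2}-\frac1r+\cW(r)\,.
\end{equation}
Here $\cK=\operatorname{diag}(\kappa_i)$, $\Lambda=-\Delta_{\Sp}\geq0$, and the self-adjoint operator $\cW(r)$ satisfies $\|\cW(r)\|\lesssim r^{-2}$ and $\|\cW'(r)\|\lesssim r^{-3}$. By \ref{H3}, the norms of $w$, $w'$ and $\Lambda^{1/2}w$ decay exponentially. In the rest of this section $r$ is large enough for $\cA(r)\geq\kappa_0^2$ to hold, where $\kappa_0\coloneqq\frac12\min_i\kappa_i$.

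The function $n\coloneqq\|w\|^2$ is convex, because $n''=2\|w'\|^2+2\langle w,\cA w\rangle$. It tends to zero, so it is non-increasing. If it vanished at some point, then $\mathbf u=(u_i)$ would vanish outside a ball. Since $|\Delta\mathbf u|\leq C|\mathbf u|$ locally away from the nuclei, unique continuation \cite{Aro} would give $\mathbf u=0$. Hence $n>0$. We write $\langle T\rangle\coloneqq\langle w,Tw\rangle/n$ and introduce
\[
\nu\coloneqq-\frac{n'}{2n}\,,\qquad
\sigma\coloneqq\frac{\|w'+\nu w\|^2}{n}=\frac{\|w'\|^2}{n}-\nu^2\,,\qquad
\lambda\coloneqq\langle\Lambda\rangle\,.
\]
These three functions are non-negative. The quantity we shall study is
\begin{equation}\label{eq:p}
\boxed{p\coloneqq\langle\cA\rangle-\sigma+\frac1r=\langle\cK^2\rangle+\frac\lambda{r^2}+\langle\cW\rangle-\sigma\,.}
\end{equation}

\subsection{A monotonicity formula}

\begin{lemma}[Almost monotonicity]\label{lem:mono}
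For large $r$ we have $\kappa_0\leq\nu\leq\sqrt p$. There exists $\kappa\geq\kappa_0$ such that
\begin{equation}\label{eq:Theta}
\Theta(r)\coloneqq\int_r^\infty\Big(4\nu\sigma+\frac{2\lambda}{s^3}\Big)\diff s=p(r)-\kappa^2+O(r^{-2})\,.
\end{equation}
In particular $p\to\kappa^2$ and $\limsup\nu\leq\kappa$.
\end{lemma}

\begin{proof}
The formula for $n''$ gives the Riccati equation
\begin{equation}\label{eq:ric}
\nu'=\nu^2-\langle\cA\rangle-\sigma=\nu^2-p+\frac1r-2\sigma\,.
\end{equation}
Thus $\nu'\leq\nu^2-\kappa_0^2$. If $\nu<\kappa_0$ at some point, then $\nu$ decreases at a fixed rate from there on and becomes negative, which is impossible. So $\nu\geq\kappa_0$, and $n(s)\leq n(r)e^{-2\kappa_0(s-r)}$ for $s\geq r$.

Let $e\coloneqq p-\nu^2-1/r$, so that $ne=\langle w,\cA w\rangle-\|w'\|^2$. By \eqref{eq:ode},
\[
(ne)'=\langle w,\cA'w\rangle\,,\qquad\cA'=-\frac{2\Lambda}{r^3}+\frac1{r^2}+\cW'\leq\frac C{r^2}\,.
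\]
Since $ne\to0$, integrating from $r$ to $\infty$ yields $e\geq-Cr^{-2}$. Hence $p\geq\nu^2$ for large $r$.

Next, $e'=\langle\cA'\rangle+2\nu e$, and \eqref{eq:ric} reads $\nu'=-e-2\sigma$. The terms containing $e$ cancel in the derivative of $p=e+\nu^2+1/r$, and we obtain
\[
p'=\langle\cA'\rangle-4\nu\sigma-\frac1{r^2}=-4\nu\sigma-\frac{2\lambda}{r^3}+\langle\cW'\rangle\,.
\]
The last term is $O(r^{-3})$ and $p\geq\kappa_0^2$. Therefore $p$ has a limit $\kappa^2\geq\kappa_0^2$, and \eqref{eq:Theta} follows by integration.
\end{proof}

\begin{lemma}[Rate of convergence]\label{lem:rate}
We have $\Theta(r)\lesssim r^{-2}\ln r$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:K2}
\langle\cK^2\rangle\leq\kappa^2+O(r^{-4})\,.
\end{equation}
This is clear if no $\kappa_i$ exceeds $\kappa$. Otherwise, let $P$ project on the components with $\kappa_i>\kappa$, and choose $k',k$ with $\kappa<k'<k<\min\{\kappa_i:\kappa_i>\kappa\}$. The projection $P$ commutes with $\cK$ and $\Lambda$. For $r$ larger than some $r_1$, equation \eqref{eq:ode} therefore gives Kato's inequality
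\[
\|Pw\|''\geq k^2\|Pw\|-Cr^{-2}\|w\|
\]
in the sense of distributions. By the maximum principle,
\[
\|Pw(r)\|\lesssim e^{-k(r-r_1)}+\int_{r_1}^\infty e^{-k|r-s|}s^{-2}\|w(s)\|\diff s\,.
\]
By Lemma~\ref{lem:mono} we may choose $r_1$ such that $0\leq\nu\leq k'$ on $[r_1,\infty)$. Then $\|w(s)\|\leq e^{k'|r-s|}\|w(r)\|$ for all $r,s\geq r_1$. This bounds both terms on the right by $Cr^{-2}\|w(r)\|$. Since $\cK^2\leq\kappa^2+CP$, we get \eqref{eq:K2}.

From \eqref{eq:p}, \eqref{eq:Theta} and \eqref{eq:K2} we deduce $\Theta\leq(\lambda+C)r^{-2}$. On the other hand, $\Theta'\leq-2\lambda r^{-3}$ by definition. Thus
\[
(r^2\Theta)'=2r\Theta+r^2\Theta'\leq\frac{2C}r\,,
\]
and the lemma follows.
\end{proof}

\subsection{Exact decay}

\begin{proof}[Proof of Theorem~\ref{th:orb}]
Let $\kappa$ be given by Lemma~\ref{lem:mono}. Set $\beta=1/(2\kappa)$, $\theta=\kappa-\beta/r$ and $\zeta=\nu-\theta$. Equation \eqref{eq:ric} becomes
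\[
\zeta'=(\nu+\theta)\zeta+g\,,\qquad g\coloneqq\kappa^2-p-2\sigma+\frac{\beta^2-\beta}{r^2}\,.
\]
By Lemmas~\ref{lem:mono} and~\ref{lem:rate}, we have $p-\kappa^2=O(r^{-2}\ln r)$ and
\begin{equation}\label{eq:sig}
\int_r^\infty\sigma\diff s\leq\frac{\Theta(r)}{4\kappa_0}\lesssim\frac{\ln r}{r^2}\,.
\end{equation}
So $g$ is integrable at infinity. Since $\zeta$ is bounded and $\nu+\theta\geq\kappa_0$, we have
\[
|\zeta(r)|\leq\int_r^\infty e^{-\kappa_0(s-r)}|g(s)|\diff s\,,
\]
and $\zeta$ is integrable too. Now $(\ln\|w\|)'=-\theta-\zeta$. Hence $r^{-\beta}e^{\kappa r}\|w(r)\|$ converges to a \emph{positive} limit.

The derivative of $w/\|w\|$ is $(w'+\nu w)/\|w\|$, which has norm $\sqrt\sigma$. By \eqref{eq:sig} and the Cauchy--Schwarz inequality, $\int_r^{2r}\sqrt\sigma\lesssim(r^{-1}\ln r)^{1/2}$. This is summable over dyadic values of $r$, so $w/\|w\|$ converges in norm. We have proved that $r^{-\beta}e^{\kappa r}w(r)$ has a limit $f\neq0$, which is \eqref{eq:orb}.

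Finally, let $\varphi$ be a smooth vector function on $\Sp$. By \eqref{eq:ode},
\[
\langle\varphi,w\rangle''=\big(\langle\varphi,\cK^2f\rangle+o(1)\big)r^\beta e^{-\kappa r}\,.
\]
Integrating twice from infinity gives $\kappa^2\langle\varphi,f\rangle=\langle\varphi,\cK^2f\rangle$. Thus $\cK^2f=\kappa^2f$. This shows that $\kappa$ is one of the $\kappa_i$, and that $f_i=0$ when $\kappa_i\neq\kappa$.
\end{proof}

\section{Construction of trial states}\label{sec:trial}

We consider two systems $A$ and $B$. Each consists of nuclei and of orthonormal orbitals, denoted by $(a_i)$ and $(b_j)$, which satisfy the exponential bounds in \ref{H3}. We rotate them about the origin by $R_A,R_B\in SO(3)$, acting on the space variable only, and then translate $B$ by $Le_1$. The symbols $a_i$, $b_j$, $\gamma_A$, $\rho_A$, $V_A$, $Q_A$ and so on refer to the systems in their new positions. Their energies in isolation are $\cE_A$ and $\cE_B$.

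The trial state $\gamma$ is the orthogonal projection on the span of all the $a_i$ and $b_j$. Its energy $\cE(\gamma)$ is computed with all the nuclei of $A$ and $B$.

\subsection{Energy of the trial state}
The electrostatic interaction and the two overlap integrals that we need are
\[
\cC\coloneqq\iint\frac{\mathrm dQ_A(x)\diff Q_B(y)}{|x-y|}\,,\qquad
\cS\coloneqq\int\sqrt{\rho_A\rho_B}\,,\qquad
\cT\coloneqq\int(V_A+V_B)\sqrt{\rho_A\rho_B}\,.
\]

\begin{lemma}[Energy expansion]\label{lem:HL}
For large $L$, and uniformly in the rotations,
\begin{equation}\label{eq:crude}
\cE(\gamma)=\cE_A+\cE_B+\cC+O(e^{-cL})\,.
\end{equation}
If $A$ and $B$ are bound states, then
\begin{equation}\label{eq:fine}
\cE(\gamma)\leq\cE_A+\cE_B+\cC-2X(\gamma_A,\gamma_B)+C\Big(\cS\cT+\frac{\cS^2}L\Big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $T$ be the linear map sending the canonical basis of $\C^{N_A+N_B}$ to the list of orbitals $(a_i),(b_j)$. Then $TT^*=\gamma_A+\gamma_B$ and $T^*T=1+\Sigma$. The matrix $\Sigma$ has zero diagonal blocks, and its other entries are bounded by $\cS=O(e^{-cL})$. For large $L$ we thus have
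\[
\gamma=T(1+\Sigma)^{-1}T^*=\gamma_A+\gamma_B+\delta\,,\qquad\delta\coloneqq T\,\Xi\,T^*\,,\qquad\Xi\coloneqq(1+\Sigma)^{-1}-1\,.
\]
The off-diagonal blocks of $\Xi$ are $O(\cS)$ and its diagonal blocks are $O(\cS^2)$.

Put $W_A\coloneqq-V_A+\rho_A\ast\coul-K_{\gamma_A}$, define $W_B$ likewise, and let $F\coloneqq-\Delta+W_A+W_B$. Since $\cE$ is quadratic, we have the exact formula
\begin{equation}\label{eq:exact}
\cE(\gamma)=\cE_A+\cE_B+\cC-2X(\gamma_A,\gamma_B)+\tr(T^*FT\,\Xi)+D(\rho_\delta,\rho_\delta)-X(\delta,\delta)\,.
\end{equation}
The matrix $T^*FT$ is uniformly bounded. Hence the last four terms are $O(e^{-cL})$, which proves \eqref{eq:crude}.

For \eqref{eq:fine} we first note that $X(\delta,\delta)\geq0$. Also $|\rho_\delta|\lesssim\cS\sqrt{\rho_A\rho_B}+\cS^2(\rho_A+\rho_B)$, so that $D(\rho_\delta,\rho_\delta)\lesssim\cS^2e^{-cL}$. It remains to bound the trace in \eqref{eq:exact}.

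Let $\varepsilon$ be the diagonal matrix of the orbital energies of $A$ and $B$. The Hartree--Fock equations give $Fa_i=\varepsilon_ia_i+W_Ba_i$ and $Fb_j=\varepsilon_jb_j+W_Ab_j$. We compute $\langle a_i,Fb_j\rangle$ with each of these two formulas and take the mean. This gives
\[
T^*FT=\tfrac12\big(\varepsilon(1+\Sigma)+(1+\Sigma)\varepsilon\big)+\mathbf W\,,
\]
where the Hermitian matrix $\mathbf W$ has entries
\[
\mathbf W_{ii'}=\langle a_i,W_Ba_{i'}\rangle\,,\qquad
\mathbf W_{jj'}=\langle b_j,W_Ab_{j'}\rangle\,,\qquad
\mathbf W_{ij}=\tfrac12\big(\langle W_Aa_i,b_j\rangle+\langle a_i,W_Bb_j\rangle\big)\,.
\]
We have $(1+\Sigma)\Xi=\Xi(1+\Sigma)=-\Sigma$ and $\tr(\varepsilon\Sigma)=0$. The orbital energies therefore cancel exactly:
\[
\tr(T^*FT\,\Xi)=\tr(\mathbf W\,\Xi)\,.
\]
The diagonal blocks of $\mathbf W$ are $O(1/L)$, by exponential localization. For the other blocks, we use $\rho_A\ast\coul\lesssim(1+r_A)^{-1}\lesssim V_A$. It implies the pointwise bound $|W_Aa_i|\lesssim V_A\sqrt{\rho_A}$, and the same holds for $B$. Thus $|\mathbf W_{ij}|\lesssim\cT$, and $|\tr(\mathbf W\,\Xi)|\lesssim\cS\cT+\cS^2/L$.
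\end{proof}

\subsection{Averaged interaction terms}
In this subsection and the next, $A$ and $B$ are neutral bound states with the same decay rate $\kappa$. The rotations $R_A$ and $R_B$ are independent and uniformly distributed, and $\Av$ denotes the expectation. We set $h(r)\coloneqq r^{\beta-1}e^{-\kappa r}$.

\begin{lemma}[Error terms]\label{lem:av}
For large $L$ we have
\[
\Av\,\cS^2\lesssim L^{4\beta}e^{-2\kappa L}\,,\qquad
\Av\,\cT^2\lesssim L^{4\beta-2}e^{-2\kappa L}\,,\qquad
\Av\,\cC\leq CL^{2\beta-2}e^{-2\kappa L}\,.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{th:orb} and the boundedness of the orbitals,
\begin{equation}\label{eq:rhobar}
(\Av\rho_A)^{1/2}\lesssim(1+r_A)^{\beta-1}e^{-\kappa r_A}\,,\qquad
(\Av\rho_B)^{1/2}\lesssim(1+r_B)^{\beta-1}e^{-\kappa r_B}\,.
\end{equation}
Minkowski's inequality and independence give $(\Av\,\cS^2)^{1/2}\leq\int(\Av\rho_A)^{1/2}(\Av\rho_B)^{1/2}$. By Lemma~\ref{lem:conv} in the appendix, this is $O(L^{2\beta}e^{-\kappa L})$.

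For $\cT$, we argue in the same way with $V_A^2\rho_A$ in place of $\rho_A$, and then exchange the roles of $A$ and $B$. Choose $r_0\geq1$ such that all the nuclei lie within $r_0/2$ of their center of rotation. For $r_A\geq r_0$ we have $(\Av V_A^2\rho_A)^{1/2}\lesssim r_A^{\beta-2}e^{-\kappa r_A}$. Since $\beta>0$, Lemma~\ref{lem:conv} applies and this region contributes $O(L^{2\beta-1}e^{-\kappa L})$. On $\{r_A\leq r_0\}$ the function $V_A^2\rho_A$ is integrable, so this region contributes $O(h(L))$, which is smaller.

Finally, $\Av\,\cC=\int\phi\diff(\Av Q_B)$ with $\phi\coloneqq(\Av Q_A)\ast\coul$. The measure $\Av Q_A$ is radial and neutral. For $|x|\geq r_0$, Newton's theorem and \eqref{eq:rhobar} give
\[
0\leq\phi(x)=\int_{|y|>|x|}\Big(\frac1{|x|}-\frac1{|y|}\Big)\Av\rho_A(y)\diff y\lesssim h(|x|)^2\,.
\]
Moreover, $\phi\geq-C$ everywhere. Therefore
\[
\Av\,\cC\leq Z_B\sup_{r_B\leq r_0}\phi+C\int_{r_A\leq r_0}\Av\rho_B\lesssim h(L)^2\,.\qedhere
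\]
\end{proof}

\subsection{The exchange term}
Let $G_A$ and $G_B$ be the matrices \eqref{eq:G} of the two bound states. We define
\begin{equation}\label{eq:CAB}
C_{AB}\coloneqq\frac{4\pi^2}{\kappa^2}\frac{\Gamma(2\beta+1)^2}{\Gamma(4\beta+2)}\tr(G_AG_B)\,.
\end{equation}

\begin{lemma}[Logarithmic gain]\label{lem:X}
As $L\to\infty$, we have
\[
2\,\Av X(\gamma_A,\gamma_B)\geq\big(C_{AB}+o(1)\big)L^{4\beta-1}e^{-2\kappa L}\ln L\,.
\]
\end{lemma}

\begin{proof}
We use the Fefferman--de la Llave formula \cite{FdlL}
\[
\frac1{|x-y|}=\frac1\pi\int_0^\infty\frac{\mathrm dt}{t^5}\int_{\R^3}\mathbf 1_{B(z,t)}(x)\mathbf 1_{B(z,t)}(y)\diff z\,,
\]
where $B(z,t)$ is the ball of center $z$ and radius $t$. It gives
\begin{equation}\label{eq:FdlL}
2X(\gamma_A,\gamma_B)=\frac1\pi\int_0^\infty\frac{\mathrm dt}{t^5}\int_{\R^3}J(z,t)\diff z\,,
\end{equation}
with
\[
J(z,t)\coloneqq\iint_{B(z,t)^2}\tr\big(\gamma_A(x,y)\gamma_B(y,x)\big)\diff x\diff y=\sum_{i,j}\Big|\int_{B(z,t)}a_i^*b_j\Big|^2\geq0\,.
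\]
We may thus assume that $\tr(G_AG_B)>0$, and we may discard any set of balls. Fix $\epsilon\in(0,1/4)$. We keep only the balls with $z=(\tau L,z_\perp)$ and
\begin{equation}\label{eq:range}
\epsilon\leq\tau\leq1-\epsilon\,,\qquad L^{1/2+\epsilon}\leq t\leq L^{1-\epsilon}\,,\qquad|z_\perp|\leq(1-\epsilon)t\,.
\end{equation}
For fixed $\epsilon$, all the $o(1)$ below are uniform in this range.

\medskip
\noindent\emph{Step 1: the averaged kernels.} Let $f^r$ be the vector function on the left of \eqref{eq:orb}, for the system $A$ before rotation. For $\omega,\omega'\in\Sp$,
\[
\frac{\Av\gamma_A(r\omega,r'\omega')}{h(r)h(r')}=\sum_i\Av\Big[f_i^r(R_A^{-1}\omega)\,f_i^{r'}(R_A^{-1}\omega')^*\Big]\,.
\]
Each of $R_A^{-1}\omega$ and $R_A^{-1}\omega'$ is uniformly distributed on $\Sp$. Let $\tilde f$ be a continuous function close to $f$ in $L^2$. By the Cauchy--Schwarz inequality, replacing $f^r$ and $f^{r'}$ by $\tilde f$ changes the right side by $O(\|f^r-\tilde f\|+\|f^{r'}-\tilde f\|)$, uniformly in $\omega$ and $\omega'$. Since $\tilde f$ is uniformly continuous, it follows that the right side tends to $G_A$ when $r,r'\to\infty$ and $|\omega-\omega'|\to0$. The same holds for $B$.

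A ball satisfying \eqref{eq:range} lies at a distance of order $L$ from both centers, and its radius is $o(L)$. By independence, we conclude that
\begin{equation}\label{eq:J}
\Av J(z,t)=\big(\tr(G_AG_B)+o(1)\big)\Big(\int_{B(z,t)}h(r_A)h(r_B)\diff x\Big)^2\,.
\end{equation}

\medskip
\noindent\emph{Step 2: the tube.} Since $L^{(1+\epsilon)/2}=o(t)$, the ball $B(z,t)$ contains the cylinder
\[
|x_\perp|\leq L^{(1+\epsilon)/2}\,,\qquad|x_1-\tau L|\leq(1-o(1))\sqrt{t^2-|z_\perp|^2}\,.
\]
On this cylinder, $r_A=(1+o(1))\tau L$ and $r_B=(1+o(1))(1-\tau)L$. Furthermore,
\[
r_A+r_B\leq L+\frac{|x_\perp|^2}{2x_1}+\frac{|x_\perp|^2}{2(L-x_1)}=L+\frac{(1+o(1))|x_\perp|^2}{2L\tau(1-\tau)}\,.
\]
The resulting Gaussian in $x_\perp$ has width of order $\sqrt L$, which is much smaller than the radius of the cylinder. Integrating it, we find
\begin{equation}\label{eq:tube}
\int_{B(z,t)}h(r_A)h(r_B)\diff x\geq(2-o(1))\,\ell(\tau)\sqrt{t^2-|z_\perp|^2}\,,
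\end{equation}
where
\[
\ell(\tau)\coloneqq\frac{2\pi}\kappa L^{2\beta-1}\big(\tau(1-\tau)\big)^\beta e^{-\kappa L}\,.
\]

\medskip
\noindent\emph{Step 3: sum over the scales.} We insert \eqref{eq:J} and \eqref{eq:tube} into \eqref{eq:FdlL}, and we use
\[
\int_{|z_\perp|\leq(1-\epsilon)t}4(t^2-|z_\perp|^2)\diff z_\perp=2\pi t^4(1-O(\epsilon))\,,\qquad
\int_{L^{1/2+\epsilon}}^{L^{1-\epsilon}}\frac{\mathrm dt}t=\Big(\frac12-2\epsilon\Big)\ln L\,.
\]
This yields
\[
2\,\Av X(\gamma_A,\gamma_B)\geq\big(1-O(\epsilon)-o(1)\big)\tr(G_AG_B)\,L\ln L\int_\epsilon^{1-\epsilon}\ell(\tau)^2\diff\tau\,.
\]
We let $L\to\infty$ and then $\epsilon\to0$. The Beta integral $\int_0^1(\tau(1-\tau))^{2\beta}\diff\tau$ gives the constant \eqref{eq:CAB}.
\end{proof}

\subsection{Two mechanisms of attraction}

\begin{prop}[Attraction by exchange]\label{prop:ex}
Let $A$ and $B$ be neutral bound states with the same decay rate $\kappa$. For every large $L$ there are rotations such that
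\[
\cE(\gamma)\leq\cE_A+\cE_B-\big(C_{AB}+o(1)\big)L^{4\beta-1}e^{-2\kappa L}\ln L\,.
\]
We have $C_{AB}>0$ if $B$ is a copy of $A$. In general, $C_{AB}>0$ after a suitable unitary transformation of the spin of $B$.
\end{prop}

\begin{proof}
We take the expectation of \eqref{eq:fine}. By Lemma~\ref{lem:av} and the Cauchy--Schwarz inequality,
\[
\Av\Big[\cC+C\Big(\cS\cT+\frac{\cS^2}L\Big)\Big]\leq C'L^{4\beta-1}e^{-2\kappa L}\,.
\]
Lemma~\ref{lem:X} then gives the stated bound for $\Av\,\cE(\gamma)$, and hence for some choice of rotations.

If $B$ is a copy of $A$, then $\tr(G_AG_B)=\tr(G_A^2)>0$. In general, a unitary $\mathcal U$ on $\C^q$ maps $B$ to a bound state with the same energy, and $G_B$ to $\mathcal UG_B\mathcal U^*$. The mean of $\tr(G_A\mathcal UG_B\mathcal U^*)$ over the unitary group is $\tr(G_A)\tr(G_B)/q>0$.
\end{proof}

The second mechanism is the classical one: a multipole polarizes its neighbor.

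\begin{prop}[Attraction by induction]\label{prop:ind}
Let $A$ and $B$ be neutral bound states, and assume that $A$ is not fully screened. For every large $L$, there is a state of the combined system with energy strictly less than $\cE_A+\cE_B$.
\end{prop}

\begin{proof}
Let $n\geq1$ be the order of the first non-zero multipole of $A$, and let $\phi\coloneqq Q_A\ast\coul$. The multipole expansion gives $\phi(r\omega)=Y(\omega)r^{-n-1}+O(r^{-n-2})$ for a spherical harmonic $Y\neq0$, and it can be differentiated. We fix $R_A$ so that $Y(e_1)\neq0$. Then $g\coloneqq\nabla\phi(Le_1)$ tends to zero and satisfies $|g|\geq cL^{-n-2}$.

Take $R_B$ uniformly distributed, and translate the orbitals of $B$, but not its nuclei, by a vector $v$ with $|v|\leq1$. The energy of $B$ is a $C^2$ function of $v$, because $\rho_B\ast\coul$ is $C^2$. The linear term averages to zero over $R_B$. So the mean energy of $B$ increases by at most $C|v|^2$.

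After averaging, the nuclear charge of $B$ is radial about $Le_1$ and its electronic charge is radial about $Le_1+v$. By Newton's theorem and exponential decay,
\[
\Av\,\cC=Z_B\big(\phi(Le_1)-\phi(Le_1+v)\big)+O(e^{-cL})\leq-Z_B\,g\cdot v+C|v|^2+O(e^{-cL})\,.
\]
We choose $v=\epsilon g$ with a small fixed $\epsilon>0$. The error in \eqref{eq:crude} is uniform for $|v|\leq1$, so the mean energy is at most $\cE_A+\cE_B-c'L^{-2n-4}+O(e^{-cL})$.
\end{proof}

\section{Existence of optimal geometries}\label{sec:geom}

\subsection{Splitting into neutral fragments}
We start with three elementary observations.

First, $\rho_\gamma(x)\rho_\gamma(y)\geq\tr(\gamma(x,y)\gamma(y,x))$ pointwise, so the electronic repulsion is non-negative. With Hardy's inequality we get
\begin{equation}\label{eq:coerc}
\cE(\gamma)\geq\tfrac12\Tr(-\Delta\gamma)+U-C\,,
\end{equation}
where $C$ does not depend on $\by$.

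Second, Hardy's inequality also gives $|\nabla\rho_\gamma\ast\coul|\leq4\Tr(-\Delta\gamma)$. Hence $E(\bz,\by,N)$ is continuous in $\by$.

Third, the energy is \emph{subadditive}. If $\bz$ is partitioned into parts $\bz_j$ and $\sum_jN_j=Z$, then
\begin{equation}\label{eq:sub}
I(\bz)\leq\sum_jE(\bz_j,\by_j,N_j)
\end{equation}
for all positions $\by_j$. To see this, place compactly supported trial states far apart.

The next proposition reduces stability to the binding of neutral subsystems, as Catto and Lions \cite{CL} did for density functionals.

\begin{prop}[Neutral splitting]\label{prop:split}
If $\bz$ is not stable, then it has a partition into $k\geq2$ parts which satisfies \eqref{eq:split}.
\end{prop}

\begin{proof}
By \eqref{eq:coerc}, the nuclei cannot collide along a minimizing sequence. So there is a minimizing sequence whose diameter tends to infinity. After extracting a subsequence, the nuclei form $k\geq2$ clusters $\bz_j$. The $j$th cluster has positions $c_j^{(n)}+\by_j+o(1)$, and $d_n\coloneqq\min_{j\neq j'}|c_j^{(n)}-c_{j'}^{(n)}|\to\infty$. Let $\gamma^{(n)}$ be states whose energies tend to $I(\bz)$. We write $E_j(N)\coloneqq E(\bz_j,\by_j,N)$, and $Z_j$ for the total charge of $\bz_j$.

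\medskip
\noindent\emph{Step 1: localization.} Choose a smooth partition of unity $\sum_{j=0}^k\chi_j^2=1$ with $|\nabla\chi_j|\lesssim1/d_n$. For $j\geq1$, we require that $\chi_j=1$ on $B(c_j^{(n)},d_n/8)$ and that $\chi_j$ be supported in $B(c_j^{(n)},d_n/4)$. We use the IMS formula for the kinetic energy and the bound $V\leq\sum_{j\geq1}\chi_j^2V_j+C/d_n$ for the attraction. In the repulsion, whose integrand is non-negative, we use $\sum_j\chi_j(x)^2\chi_j(y)^2\leq1$. This gives
\[
\cE(\gamma^{(n)})\geq\sum_{j=1}^k\cE_j(\gamma_j)-\frac C{d_n}\,,\qquad\gamma_j\coloneqq\chi_j\gamma^{(n)}\chi_j\,,
\]
where $\cE_j$ is the functional \eqref{eq:HF} of the $j$th cluster.

\medskip
\noindent\emph{Step 2: integer occupations.} We follow the argument of Lieb \cite{Lieb}. Each $\gamma_j$ has finite rank. Let $n_\alpha\in(0,1]$ be the non-zero eigenvalues of all the $\gamma_j$, so that $\sum n_\alpha\leq Z$. If we keep the eigenfunctions fixed, $\sum_j\cE_j(\gamma_j)$ is an affine function of the $n_\alpha$ plus $\sum_{\alpha<\alpha'}w_{\alpha\alpha'}n_\alpha n_{\alpha'}$, with $w_{\alpha\alpha'}\geq0$.

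This function is concave when we vary two of the $n_\alpha$ with their sum fixed. Without increasing it, we can therefore move all the $n_\alpha$ but one to $\{0,1\}$. The function is affine in the remaining variable, so we can move that one to $0$ or $1$ as well. The sum is still at most $Z$, since $Z$ is an integer.

Letting $n\to\infty$ and using \ref{H1}, we obtain integers $N_j$ with $\sum N_j=Z$ and $I(\bz)\geq\sum_jE_j(N_j)$. By \eqref{eq:sub} this is an equality, and no other distribution of the $Z$ electrons gives a smaller sum.

\medskip
\noindent\emph{Step 3: neutrality.} Suppose that $N_1>Z_1$ and $N_2<Z_2$. By \ref{H1} we have $E_2(N_2+1)<E_2(N_2)$. Moving one electron from the first cluster to the second does not lower the sum, so $E_1(N_1)<E_1(N_1-1)$. By \ref{H1}--\ref{H3}, both ions have exponentially decaying minimizers; if $N_2=0$ the second one has no orbital.

We place the two ions at distance $L$ and apply \eqref{eq:crude}. Here
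\[
\cC=\frac{(Z_1-N_1)(Z_2-N_2)}L+O(L^{-2})\,,
\]
so the energy is less than $E_1(N_1)+E_2(N_2)$ for large $L$. With \eqref{eq:sub}, this contradicts $I(\bz)=\sum_jE_j(N_j)$.

Thus $N_j=Z_j$ for all $j$, and $I(\bz)=\sum_jE_j(Z_j)\geq\sum_jI(\bz_j)$. The reverse inequality follows from \eqref{eq:sub}.
\end{proof}

\subsection{Proofs of the binding theorems}

\begin{proof}[Proof of Theorem~\ref{th:gen}]
We apply Proposition~\ref{prop:split} repeatedly to any part that is not stable. This ends with a partition into stable parts which satisfies \eqref{eq:split}.

Consider any such partition, two indices $j\neq j'$, and ground states $A$ of $\bz_j$ and $B$ of $\bz_{j'}$. They are neutral bound states by \ref{H1} and \ref{H2}. If $A$ is not fully screened, or if $A$ and $B$ have the same decay rate, then Proposition~\ref{prop:ind} or Proposition~\ref{prop:ex} gives
\[
I(\bz_j\cup\bz_{j'})<I(\bz_j)+I(\bz_{j'})\,.
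\]
By subadditivity, this contradicts \eqref{eq:split}. If two parts consisted of the same charges, we could take for $B$ a copy of $A$, and we would reach the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The only partition of $(Z,Z)$ into at least two parts has two identical parts. By Theorem~\ref{th:gen}, the molecule is stable. The bound \eqref{eq:main} is Proposition~\ref{prop:ex} applied to two copies of an atomic minimizer, since the rotations do not move the two nuclei.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Write $I(\bz)=\sum_jI(\bz_j)$ with $k\geq1$ stable parts. Proposition~\ref{prop:ex} gives $I(\bz_j\cup\bz_j)<2I(\bz_j)$ for each $j$. The first claim follows by subadditivity.

If $\bz$ consists of $M$ equal charges, the parts have distinct sizes by Theorem~\ref{th:gen}. The size $m$ of the largest part then satisfies $m(m+1)/2\geq M$. That part is stable, and $m\to\infty$ with $M$.
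\end{proof}

\section{Precise energy of the hydrogen molecule}\label{sec:H2}

In this section $Z=1$ and the nuclei are at $0$ and $Le_1$. We write $u\wedge v=(u\otimes v-v\otimes u)/\sqrt2$. Then $E_L$ is the minimum, over wave functions of the form $u\wedge v$, of the Rayleigh quotient of
\[
H\coloneqq-\Delta_x-\Delta_y-V(x)-V(y)+\frac1{|x-y|}+\frac1L\,.
\]

\subsection{Heitler--London integrals}
Let $a\coloneqq(8\pi)^{-1/2}e^{-r_A/2}$ and $b\coloneqq(8\pi)^{-1/2}e^{-r_B/2}$. We have
\[
\big(H+\tfrac12\big)a\otimes b=\cI\,a\otimes b\,,\qquad\cI(x,y)\coloneqq\frac1L-\frac1{r_B(x)}-\frac1{r_A(y)}+\frac1{|x-y|}\,,
\]
and $\|\cI\,a\otimes b\|=O(1/L)$. The following integrals are classical \cite{HL,Sug,Her}:
\begin{equation}\label{eq:sug}
S\coloneqq\int ab=\Big(1+\frac L2+\frac{L^2}{12}\Big)e^{-L/2}\,,\qquad
2D(ab,ab)=\frac{S^2}L\Big(\frac65\ln L+O(1)\Big)\,.
\end{equation}
Lemma~\ref{lem:conv} gives $\int ab/r_A=\int ab/r_B=O(S/L)$. We shall need the two partial integrals
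\begin{align*}
\psi(x)&\coloneqq\int\cI(x,y)b(y)^2\diff y=e^{-L}\Big(\frac1L+\frac12\Big)-e^{-r_B(x)}\Big(\frac1{r_B(x)}+\frac12\Big)\,,\\
\tilde\psi(y)&\coloneqq\int\cI(x,y)(ab)(x)\diff x=\frac SL-\int\frac{ab}{r_B}-\frac S{r_A(y)}+\big((ab)\ast\coul\big)(y)\,.
\end{align*}
Since $r_A+r_B\geq L$ and $\big\|b/|x-\cdot|\big\|\lesssim(1+r_B(x))^{-1}$, they satisfy
\begin{equation}\label{eq:psi}
\|a\psi\|\lesssim e^{-L/2}\,,\qquad\|b\tilde\psi\|\lesssim\frac SL\,.
\end{equation}
By Lemma~\ref{lem:conv} we also have $\int a^2\psi=O(L^2e^{-L})=O(S^2/L^2)$.

For unit vectors $\sigma,\sigma'\in\C^q$, let $\Psi_0\coloneqq a\sigma\wedge b\sigma'$ and $s\coloneqq|\sigma^*\sigma'|^2$. The Rayleigh quotient of $\Psi_0$ is
\begin{equation}\label{eq:E0}
E_0=-\frac12+\frac{\int a^2\psi-s\int ab\,\tilde\psi}{1-sS^2}=-\frac12-\frac{S^2}L\Big(\frac65s\ln L+O(1)\Big)\,.
\end{equation}
Since $S^2/L=L^3e^{-L}(1+O(1/L))/144$, the choice $s=1$ gives the upper bound in Theorem~\ref{th:H2}.

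\subsection{Lower bound}
Let $\Pi$ be the orthogonal projection on the span of all the functions $a\sigma\wedge b\sigma'$. We use the standard gap estimate for two distant hydrogen atoms \cite{MS,AS}: there is $c>0$ such that, on antisymmetric functions,
\begin{equation}\label{eq:gap}
H+\tfrac12\geq c(1-\Pi)-o(1)\qquad\text{as }L\to\infty\,.
\end{equation}
It follows from the IMS formula, because the ion H$^-$ has energy strictly above $-1/2$.

\begin{proof}[Proof of Theorem~\ref{th:H2}]
Let $\Psi$ be a normalized minimizing determinant.

\medskip
\noindent\emph{Step 1: choice of the spins.} By \eqref{eq:E0} and \eqref{eq:gap}, $\|(1-\Pi)\Psi\|\to0$. Write $\Pi\Psi=\sum_kc_k\,a\sigma_k\wedge b\sigma_k'$ with orthonormal families $(\sigma_k)$ and $(\sigma_k')$, and with $c_k\geq0$. Then $\sum c_k^2\to1$. Up to $o(1)$, each $c_k^2$ is an eigenvalue of the one-body density matrix of $\Psi$, which is a projection. So $\max_kc_k\to1$.

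Choose unit vectors $\sigma,\sigma'$ which maximize $|\langle a\sigma\wedge b\sigma',\Psi\rangle|$. This maximum tends to $1$. Therefore $\Psi$ is a multiple of
\[
\tilde\Psi\coloneqq(a\sigma+\xi)\wedge(b\sigma'+\eta)=\Psi_0+\Psi_1+\Psi_2\,,\qquad
\Psi_1\coloneqq\xi\wedge b\sigma'+a\sigma\wedge\eta\,,\qquad\Psi_2\coloneqq\xi\wedge\eta\,,
\]
where $\xi$ and $\eta$ are both orthogonal to $a\sigma$ and $b\sigma'$, and $t^2\coloneqq\|\xi\|^2+\|\eta\|^2\to0$. The functions $\Psi_1$ and $\Psi_2$ are orthogonal to $\Psi_0$. They satisfy $\|\Psi_1\|^2=(1+O(S))t^2$ and $\|\Psi_2\|\leq t^2$.

By maximality, $\langle a\tau\wedge b\sigma',\tilde\Psi\rangle=0$ for every unit vector $\tau\perp\sigma$. Explicitly,
\[
\langle a\tau,\xi\rangle=S\,(\sigma')^*\sigma\,\big(S\,\tau^*\sigma'+\langle a\tau,\eta\rangle\big)=O(S^2+St)\,.
\]
The same bound holds trivially for $\tau=\sigma$, and it holds for $\langle b\tau,\eta\rangle$ by symmetry. It follows that $\|\Pi\Psi_1\|\lesssim S^2+St$. From \eqref{eq:gap} we deduce, for large $L$,
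\begin{equation}\label{eq:quad}
\big\langle\Psi_1+\Psi_2,(H-E_0)(\Psi_1+\Psi_2)\big\rangle\geq\frac c2t^2-CS^4\,.
\end{equation}

\medskip
\noindent\emph{Step 2: the cross terms.} By orthogonality and \eqref{eq:psi},
\[
\big|\langle\xi\wedge b\sigma',(H-E_0)\Psi_0\rangle\big|
=\big|\langle\xi\otimes b\sigma'-b\sigma'\otimes\xi,\ \cI\,a\sigma\otimes b\sigma'\rangle\big|
\leq t\big(\|a\psi\|+\|b\tilde\psi\|\big)\lesssim\frac{tS}L\,.
\]
The term $a\sigma\wedge\eta$ is treated in the same way. Moreover, $|\langle\Psi_2,(H-E_0)\Psi_0\rangle|\lesssim t^2/L$.

\medskip
\noindent\emph{Step 3: conclusion.} Since $\langle\Psi_0,(H-E_0)\Psi_0\rangle=0$, Step 2 and \eqref{eq:quad} give
\[
\langle\tilde\Psi,(H-E_0)\tilde\Psi\rangle\geq\frac c4t^2-\frac{CtS}L-CS^4\geq-\frac{C'S^2}{L^2}\,.
\]
As $\|\tilde\Psi\|\to1$, we obtain from \eqref{eq:E0}
\[
E_L\geq-\frac12-\frac{S^2}L\Big(\frac65s\ln L+C\Big)\,.
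\]
Because $s\leq1$, this is the required lower bound. Comparing it with the upper bound gives $1-s=O(1/\ln L)$. So $\sigma'-\sigma\to0$ up to a phase, and $\Psi$ is within $o(1)$ of $a\sigma\wedge b\sigma$ up to a phase.
\end{proof}

\appendix

\section{A convolution estimate}

\begin{lemma}\label{lem:conv}
Let $\kappa>0$ and $\alpha,\alpha'>-2$. For $L\geq1$ we have
\[
\int_{\R^3}(1+r_A)^\alpha(1+r_B)^{\alpha'}e^{-\kappa(r_A+r_B)}\diff x\lesssim L^{\alpha+\alpha'+2}e^{-\kappa L}\,.
\]
\end{lemma}

\begin{proof}
After integration over the angle around the axis, the volume element is $2\pi L^{-1}r_Ar_B\diff r_A\diff r_B$. Setting $s=r_A+r_B\geq L$, we bound the integral by
\[
\frac{2\pi}L\int_L^\infty e^{-\kappa s}\int_0^s(1+r)^{\alpha+1}(1+s-r)^{\alpha'+1}\diff r\diff s\,.
\]
Both exponents exceed $-1$. Splitting the inner integral at $r=s/2$ shows that it is $O(s^{\alpha+\alpha'+3})$. The integration over $s$ then gives the claim.
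\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S.~Agmon and L.~Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.

\bibitem{AS} I.~Anapolitanos and I.~M.~Sigal, Long-range behavior of the van der Waals force, \emph{Comm. Pure Appl. Math.} 70 (2017), 1633--1671; arXiv:1205.4652.

\bibitem{Aro} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{CL} I.~Catto and P.-L.~Lions, Binding of atoms and stability of molecules in Hartree and Thomas--Fermi type theories, Parts 1--4, \emph{Comm. Partial Differential Equations} 17 (1992), 1051--1110; 18 (1993), 305--354, 381--429 and 1149--1159.

\bibitem{Caz} J.~Cazalis, The diatomic Hartree model at dissociation, arXiv:2109.14940 (2021).

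\bibitem{Dau} F.~Daumer, \'Equations de Hartree--Fock dans l'approximation du tight-binding, \emph{Helv. Phys. Acta} 67 (1994), 237--256.

\bibitem{FdlL} C.~Fefferman and R.~de~la~Llave, Relativistic stability of matter I, \emph{Rev. Mat. Iberoamericana} 2 (1986), 119--213.

\bibitem{Fri} G.~Friesecke, The multiconfiguration equations for atoms and molecules: charge quantization and existence of solutions, \emph{Arch. Ration. Mech. Anal.} 169 (2003), 35--71.

\bibitem{FH} R.~Froese and I.~Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, \emph{Comm. Math. Phys.} 87 (1982), 429--447.

\bibitem{Goto} Y.~Goto, Binding of atoms in M\"uller theory, arXiv:1812.11754.

\bibitem{HMS} N.~C.~Handy, M.~T.~Marron and H.~J.~Silverstone, Long-range behavior of Hartree--Fock orbitals, \emph{Phys. Rev.} 180 (1969), 45--48.

\bibitem{HL} W.~Heitler and F.~London, Wechselwirkung neutraler Atome und hom\"oopolare Bindung nach der Quantenmechanik, \emph{Z. Phys.} 44 (1927), 455--472.

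\bibitem{Her} C.~Herring, Critique of the Heitler--London method of calculating spin couplings at large distances, \emph{Rev. Mod. Phys.} 34 (1962), 631--645.

\bibitem{HF} C.~Herring and M.~Flicker, Asymptotic exchange coupling of two hydrogen atoms, \emph{Phys. Rev.} 134 (1964), A362--A366.

\bibitem{Kato} T.~Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} 12 (1959), 403--425.

\bibitem{LBL} C.~Le~Bris and P.-L.~Lions, From atoms to crystals: a mathematical journey, \emph{Bull. Amer. Math. Soc.} 42 (2005), 291--363.

\bibitem{Lew} M.~Lewin, Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} 260 (2011), 3535--3595; arXiv:1009.2836.

\bibitem{Lieb} E.~H.~Lieb, Variational principle for many-fermion systems, \emph{Phys. Rev. Lett.} 46 (1981), 457--459.

\bibitem{LS} E.~H.~Lieb and B.~Simon, The Hartree--Fock theory for Coulomb systems, \emph{Comm. Math. Phys.} 53 (1977), 185--194.

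\bibitem{LT} E.~H.~Lieb and W.~E.~Thirring, Universal nature of van der Waals forces for Coulomb systems, \emph{Phys. Rev. A} 34 (1986), 40--46.

\bibitem{Lions} P.-L.~Lions, Solutions of Hartree--Fock equations for Coulomb systems, \emph{Comm. Math. Phys.} 109 (1987), 33--97.

\bibitem{MS} J.~D.~Morgan~III and B.~Simon, Behavior of molecular potential energy curves for large nuclear separations, \emph{Int. J. Quantum Chem.} 17 (1980), 1143--1166.

\bibitem{Sug} Y.~Sugiura, \"Uber die Eigenschaften des Wasserstoffmolek\"uls im Grundzustande, \emph{Z. Phys.} 45 (1927), 484--492.

\bibitem{Tel} E.~Teller, On the stability of molecules in the Thomas--Fermi theory, \emph{Rev. Mod. Phys.} 34 (1962), 627--631.

\end{thebibliography}

\end{document}
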